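\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage[british]{babel}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bX}{\mathbf X}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\prob}[1]{\mathbb P\left[#1\right]}
\newcommand{\expn}[1]{\mathbb E\left[#1\right]}
\DeclareMathOperator{\codeg}{codeg}
\DeclareMathOperator{\tr}{tr}

\title[Shannon's theorem for hypergraphs]{Shannon's theorem for hypergraphs of large degree, and list colouring with clustered codegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a multihypergraph with edges of size at most $k$ and maximum degree at most $D$. For $k=2$, Shannon's theorem bounds the chromatic index of $H$ by $3D/2$. F\"uredi, Kahn, and Seymour proved the analogous bound $(k-1+1/k)D$ for the fractional chromatic index in 1993, and the recent proof of the Alon--Kim Conjecture by Qiao, Lu, and Song gives $(k-1+1/k+o(1))D$ for the chromatic index. We remove the error term and allow arbitrary lists: for large $D$, the list chromatic index of $H$ is at most $(k-1+1/k)D$. Blow-ups of projective planes attain this bound.

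We also show that if every $t+1$ vertices lie in $o(D)$ edges, then the list chromatic index is at most $(t-1+1/t+o(1))D$, whatever the lower codegrees are. This is the list form of Kahn's strengthening of the Alon--Kim Conjecture. Both results follow from a stability theorem, which we prove by running the R\"odl Nibble below the top cluster of the codegree sequence.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{chromatic index} $\chi'(H)$ of a hypergraph $H$ is the least number of colours with which its edges can be coloured so that intersecting edges receive different colours. The \emph{list chromatic index} $\chi'_\ell(H)$ is the least $q$ such that this can be done whenever each edge must take its colour from a prescribed list of size $q$. Clearly $\chi'_\ell(H)\geq\chi'(H)\geq\Delta(H)$, where $\Delta(H)$ is the maximum degree. Our hypergraphs are finite and may have repeated edges. In 1949, Shannon~\cite{S49} proved that every multigraph satisfies $\chi'\leq 3\Delta/2$, and in 1997 Borodin, Kostochka, and Woodall~\cite{BKW97} proved the same bound for $\chi'_\ell$. A triangle with repeated edges shows that both results are sharp.

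For larger edges, projective planes take the place of the triangle. For $t\geq2$, a \emph{$t$-plane} is a projective plane of order $t-1$, or a triangle if $t=2$. It has $t^2-t+1$ points and as many lines, each line has $t$ points, and each point is on $t$ lines. Repeating every line $D/t$ times gives a $D$-regular hypergraph with $\kappa_tD$ pairwise intersecting edges, where
\[
\kappa_t\coloneqq t-1+1/t .
\]

We prove three results. The first is the exact analogue of Shannon's bound, for lists, in hypergraphs of large degree (Theorem~\ref{thm:exact}). The second replaces the size of the edges by the position at which the codegree sequence first drops (Theorem~\ref{thm:codeg}). The third says that projective planes are the only obstruction to a smaller leading constant (Theorem~\ref{thm:stab}).

\subsection{Codegrees and previous results}
A hypergraph is \emph{$k$-bounded} if its edges are non-empty and have at most $k$ vertices. It is \emph{$t$-simple} if any two edges share at most $t$ vertices. We write $\codeg(U)$ for the number of edges containing $U$, and $C_j(H)$ for the largest codegree of a $j$-set. Constants in a hierarchy $a\ll b$ are chosen from right to left.

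When $C_2(H)=o(\Delta(H))$ and $k$ is fixed, the R\"odl Nibble gives $\chi'(H)=(1+o(1))\Delta(H)$. This is due to Pippenger and Spencer~\cite{PS89}, and Kahn~\cite{K96} extended it to lists. Gould and Kelly~\cite{GK25} obtained strong error terms by using the whole sequence $C_2(H),C_3(H),\dots$. Their idea is to treat a cluster of comparable codegrees as a single unit, so that the nibble needs only the gaps between clusters. They tolerate every kind of clustering except one: $C_2(H)$ must be well below the degree.

Without that gap, the leading constant changes. F\"uredi, Kahn, and Seymour~\cite{FKS93} showed that a $k$-uniform hypergraph has fractional chromatic index at most $\kappa_k\Delta(H)$, and raised the corresponding problem for $\chi'$ (see~\cite{FHK26}). Alon and Kim~\cite{AK97} conjectured that $\chi'(H)\leq(\kappa_t+o(1))\Delta(H)$ for $t$-simple $k$-uniform $H$. Kahn conjectured that it is enough to assume $C_{t+1}(H)=o(\Delta(H))$ (see~\cite{AK97} and~\cite[Section~2.1]{KKKMO}). Following progress by Frederickson, Hao, and Kelly~\cite{FHK26}, the Alon--Kim Conjecture was recently proved.

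\begin{theorem}[Qiao, Lu, and Song~\cite{QLS26}, 2026]\label{thm:QLS}
Suppose $1/D\ll\eps,1/k$ and $1\leq t\leq k$. Every $k$-uniform $t$-simple hypergraph $H$ with $\Delta(H)=D$ satisfies $\chi'(H)\leq(\kappa_t+\eps)D$.
\end{theorem}

To our knowledge, this is the best bound known, even for $t=k$. It leaves open whether the error term is needed when $t=k$, and whether the bound holds for lists.

\subsection{Our main results}
We answer both questions for large $D$.

\begin{theorem}\label{thm:exact}
Suppose $1/D\ll1/k\leq1/2$. Every $k$-bounded hypergraph $H$ with $\Delta(H)\leq D$ satisfies
\[
\chi'_\ell(H)\leq\lfloor(k-1+1/k)D\rfloor .
\]
\end{theorem}

The bound is attained whenever a $k$-plane exists and $k$ divides $D$. Our proof does not cover small $D$.

\begin{theorem}\label{thm:codeg}
Suppose $1/D,\delta\ll\eps,1/k$ and $2\leq t\leq k$. Every $k$-bounded hypergraph $H$ with $\Delta(H)\leq D$ and $C_{t+1}(H)\leq\delta D$ satisfies $\chi'_\ell(H)\leq(\kappa_t+\eps)D$.
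\end{theorem}

The case $t=1$ is Kahn's theorem~\cite{K96}. Theorem~\ref{thm:codeg} confirms Kahn's strengthening of the Alon--Kim Conjecture. For $\chi'$ alone, that strengthening can also be reached from Theorem~\ref{thm:QLS} by splitting $H$ at random, so the main point here is the extension to lists.

Both theorems are consequences of the following one. Call a $t$-plane whose points are vertices of $H$ \emph{$(\zeta,D)$-heavy} if each of its lines has codegree at least $(1/t-\zeta)D$ in $H$.

\begin{theorem}[Stability Theorem]\label{thm:stab}
Let $2\leq t\leq k$, and suppose $\eta\ll\zeta,1/t$ and $1/D,\delta\ll\eta,1/k$. Let $H$ be a $k$-bounded hypergraph with $\Delta(H)\leq D$ and $C_{t+1}(H)\leq\delta D$. If $H$ has no $(\zeta,D)$-heavy $t$-plane, then $\chi'_\ell(H)\leq(\kappa_t-\eta)D$.
\end{theorem}

Together with the construction in~\cite{AK97}, this shows that for $t\geq2$ the constant in the Alon--Kim Conjecture is best possible if and only if a $t$-plane exists. For example, it can be lowered when $t=7$.

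\subsection{Organisation of the paper}
Section~\ref{sec:sketch} outlines the proof of Theorem~\ref{thm:stab}, and Section~\ref{sec:prelim} collects notation and tools. In Section~\ref{sec:deduce} we deduce Theorems~\ref{thm:exact} and~\ref{thm:codeg}. Sections~\ref{sec:local} and~\ref{sec:select} establish the two main lemmas, and Section~\ref{sec:nibble} combines them to prove Theorem~\ref{thm:stab}.

\section{Sketch of the proof of Theorem~\ref{thm:stab}}\label{sec:sketch}
As in~\cite{GK25}, the codegrees may cluster, but here a cluster may contain the degree itself. Each edge is cut into \emph{blocks}, which are held together by large codegrees and separated from each other by much smaller ones. Blocks with more than $t$ vertices carry negligible weight. For each colour we choose a random matching of blocks, and an edge keeps the colour only if all its blocks are chosen. Two edges keeping the same colour then intersect only if they share a whole block. The blocks thus behave like vertices of a hypergraph with small codegrees, and the bipartite matching theorem of~\cite{GK25} finishes the colouring.

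For this to work, different blocks of an edge should be chosen independently, so the matching should be produced by a local rule. The reduction to local random matchings of blocks is also the framework of Qiao, Lu, and Song~\cite{QLS26}; Kahn and Kayll~\cite{KK97} earlier combined the nibble with random matchings to handle large pair codegrees. We need two further ingredients.

The first is a local rule that beats the constant $\kappa_t$ (Section~\ref{sec:local}). A local random walk turns the fractional matching of blocks into a nearly basic one. We peel this as in F\"uredi, Kahn, and Seymour~\cite{FKS93} and Chan and Lau~\cite{CL12}, and find a surplus everywhere except on copies of planes. The walk may create such copies even when $H$ has no heavy plane. However, each copy then has a line that is often absent, and this lets us pass a surplus to every block.

The second ingredient deals with lists (Section~\ref{sec:select}). As in~\cite{QLS26}, we obtain a distribution of local rules, each of which may fail at some blocks. For ordinary colouring one can share the rules evenly among the colours. For lists this breaks down, because if the palette is large then some list may consist of colours that all received the same rule. We therefore let the rule of a colour vary slowly from vertex to vertex. The Selection Lemma shows that this can be done so that every list sees the right mixture. Its proof uses a random walk orthogonal to the gradients of the constraints, a device from discrepancy theory~\cite{LM15,LRR17}. Here every vertex runs its own walk, and all the walks are driven by the same noise.

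\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $[n]=\{1,\dots,n\}$ and $z_+=\max\{z,0\}$, and $\|\cdot\|$ is the Euclidean norm. A \emph{family} $\cB$ is a finite collection of distinct non-empty finite sets. For $\beta\in\cB$, let $N[\beta]$ be the set of members meeting $\beta$, including $\beta$ itself. A \emph{fractional matching} is a vector $x\in[0,1]^{\cB}$ with $\sum_{\beta\ni v}x_\beta\leq1$ for all $v$. We put $x(F)=\sum_{\beta\in F}x_\beta$.

A random matching $\bM\subseteq\cB$ is \emph{$R$-local} if there are independent random variables, one for each member of $\cB$, such that each event $\{\beta\in\bM\}$ is determined by the variables within distance $R$ of $\beta$ in the line graph of $\cB$. The rule determining this event may depend on the whole input.

We use two elementary facts about planes. First, $t^2-t+1$ pairwise intersecting $t$-sets with maximum degree at most $t$ form a $t$-plane, since all degrees must equal $t$ and all intersections must be single points. Second, a set $S$ of at most $t$ points that meets every line of a $t$-plane is a line. Indeed, the $t$ lines through a point outside $S$ each meet $S$ exactly once, so $|S|=t$ and a line through two points of $S$ lies in $S$.

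\subsection{Tools}
We use the Chernoff--Hoeffding bounds and the symmetric Lov\'asz Local Lemma~\cite{AS}. We also use the Erd\H os--Tur\'an inequality~\cite{KN}: for reals $y_1,\dots,y_n$, an integer $J\geq1$, and an arc $I$ of $\mathbb R/2\pi\mathbb Z$ of length $2\pi\lambda$,
\begin{equation}\label{eq:ET}
\bigl|\,|\{c:y_c\in I\}|-\lambda n\bigr|=O\Bigl(\frac nJ+\sum_{j=1}^J\frac1j\Bigl|\sum_{c=1}^ne^{\mathrm ijy_c}\Bigr|\Bigr).
\end{equation}

A hypergraph is \emph{bipartite} with parts $X,Y$ if each edge has exactly one vertex in $X$.

\begin{theorem}[Gould and Kelly~{\cite[Theorem 1.6]{GK25}}]\label{thm:GK}
Suppose $1/D\ll1/A\ll\gamma\ll1/k$. Let $G$ be a $(k+1)$-bounded bipartite hypergraph with parts $X,Y$ and $C_j(G)\leq D_j$, where $D_2\geq\dots\geq D_{k+1}$. Let $B\geq1$ satisfy $B^2\leq D/D_2$ and $B^{j-1}\leq D/D_j$ for $4\leq j\leq k+1$. If the degrees in $Y$ are at most $D$ and those in $X$ are at least $(1+B^{-1+\gamma}\log^AD)D$, then some matching covers $X$.
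\end{theorem}

We need the following consequence, which could also be derived from~\cite{DP22}. The halving argument is standard; compare~\cite{LS07}.

\begin{lemma}\label{lem:bip}
Suppose $1/D,\delta\ll\eps,1/k$. Let $G$ be a $(k+1)$-bounded bipartite hypergraph with parts $X,Y$ and $C_2(G)\leq\delta D$. If the degrees in $Y$ are at most $D$ and those in $X$ are at least $(1+\eps)D$, then some matching covers $X$.
\end{lemma}
\begin{proof}
We may assume that $\eps<1/2$ and, deleting edges, that all degrees are at most $2D$. Choose $d$ with $1/D,\delta\ll1/d\ll\eps,1/k$, and put $d_i=D/2^i$. For $i=0,1,\dots$, while $d_i\geq2d$, keep each edge with probability $1/2$. By Hoeffding's inequality and the Local Lemma, there is an outcome in which every degree and every pair codegree is halved up to an error of $d_i^{2/3}$. Inductively, after $i$ rounds each of them is within $10d_i^{2/3}$ of $2^{-i}$ times its original value.

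At the end $d\leq d_i<2d$. With $D'=(1+\eps/3)d_i$, the degrees in $Y$ are at most $D'$, those in $X$ are at least $(1+\eps/3)D'$, and all codegrees are at most $(D')^{3/4}$. Apply Theorem~\ref{thm:GK} with $B=(D')^{1/(8k)}$.
\end{proof}

\section{Consequences of stability}\label{sec:deduce}
\begin{proof}[Proof of Theorem~\ref{thm:codeg}]
Assume $\eps\leq1$, and put $D'=(1+\eps/t)D$ and $\zeta=\eps/(4t^2)$. Two lines of a $t$-plane span at least $t+1$ points, so at most $\delta D$ edges contain both. A point of a $(\zeta,D')$-heavy plane would therefore have degree at least $(1-t\zeta)D'-t^2\delta D>D$. So there is no such plane, and Theorem~\ref{thm:stab} gives $\chi'_\ell(H)\leq\kappa_tD'\leq(\kappa_t+\eps)D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Put $q=\lfloor\kappa_kD\rfloor$, $\zeta=1/(10k^6)$ and $b=k^3\zeta D$, and fix lists $L(e)$ of size $q$. We use induction on the number of edges, with $D$ fixed. By Theorem~\ref{thm:stab} with $t=k$, we may assume that $H$ has a $(\zeta,D)$-heavy $k$-plane $\Pi$. Let $E_\Pi$ consist of the edges that are copies of lines of $\Pi$, and let $E'$ consist of the other edges meeting $V(\Pi)$.

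Every line has at least $(1/k-\zeta)D$ copies, so each point lies in at most $k\zeta D$ edges of $E'$. Hence $a\coloneqq\sum_{e\in E'}|e\cap V(\Pi)|\leq b$. Summing the degrees of the points gives $k|E_\Pi|+a\leq(k^2-k+1)D$, so
\begin{equation}\label{eq:count}
|E_\Pi|+\lfloor a/k\rfloor\leq q .
\end{equation}

For $S\subseteq E_\Pi$ write $L(S)=\bigcup_{e\in S}L(e)$. Call $S$ \emph{critical} if $|S|>q-b$ and $|L(S)|<q+b$. By~\eqref{eq:count}, a critical set omits fewer than $b$ members of $E_\Pi$. Call a colour \emph{popular} if every line has at least $b$ copies whose lists contain it.

If there is a critical set, fix one, $S_0$, and let $Q$ be the set of unpopular colours in $L(S_0)$. Otherwise let $Q=\emptyset$. Each colour of $Q$ is missing from the lists of at least $(1/k-\zeta)D-2b\geq D/(2k)$ members of $S_0$, while each such list misses fewer than $b$ colours of $L(S_0)$. Thus $|Q|\leq2kqb/D\leq D/(5k)$.

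Colour the edges outside $E_\Pi\cup E'$ by induction. An edge of $E'$ meets at most $(k-1)D+k\zeta D<q-|Q|$ edges outside $E_\Pi$, so we can colour $E'$ greedily without using $Q$. For $e\in E_\Pi$, let $L'(e)$ be the set of colours of $L(e)$ that are still available. Only colours used on $E'$ have been removed, and there are at most $b$ of these. It suffices to verify Hall's condition for the lists $L'$.

Suppose that $|L'(S)|<|S|$ for some $S\subseteq E_\Pi$. Then $S$ is critical, so $S_0$ exists, and since $|E_\Pi|>2b$ there is an edge $e_0\in S\cap S_0$. Consider $c\in L(e_0)\setminus L'(S)$. This colour is used on $E'$, so $c\notin Q$ and $c$ is popular. Every line therefore has a copy in $S$ from whose list $c$ was removed. So the edges of $E'$ coloured $c$ together meet every line, and hence cover at least $k$ points. There are at most $\lfloor a/k\rfloor$ such colours. By~\eqref{eq:count}, $|L'(S)|\geq q-\lfloor a/k\rfloor\geq|S|$, a contradiction.
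\end{proof}

\section{Local random matchings}\label{sec:local}
From now on we fix $t\geq2$ and write $\kappa=\kappa_t$. We may assume $0<\zeta\leq1/t$. Given a fractional matching $x$ of a family $\cB$, call $\beta$ \emph{light} if $x_\beta<1/t-\zeta$, and \emph{heavy} otherwise. Call $x$ \emph{$\zeta$-plane-free} if every $t$-plane contained in $\cB$ has a light line. We begin with a rule that works for most members.

\begin{lemma}\label{lem:average}
Suppose $\eta\ll\zeta,1/t$ and $1/R\ll\eps,\eta,1/\Delta$. Let $\cB$ be a $t$-bounded family of maximum degree at most $\Delta$, with a $\zeta$-plane-free fractional matching $x$. Then there is an $R$-local random matching $\bM\subseteq\cB$ such that
\[
\sum_{\beta\in\cB}\Bigl(\frac{x_\beta}{\kappa-\eta}-\prob{\beta\in\bM}\Bigr)_+\leq\eps|\cB| .
\]
\end{lemma}
\begin{proof}
Choose $\eta\ll\theta\ll\zeta,1/t$ and $1/R\ll1/m\ll\alpha\ll\eps,\eta,1/\Delta$. Put $n=|\cB|$ and $d=t(t-1)$, so that $\kappa=(d+1)/t$.

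\smallskip\noindent\emph{Step 1: Making the support sparse.}
Let $A$ be the incidence matrix of $\cB$, with rows indexed by vertices, and let $A_F$ be its restriction to the columns in $F\subseteq\cB$. The row sums of $A_F^{\mathsf T}A_F$ are at most $\lambda\coloneqq t\Delta$, so its eigenvalues lie in $[0,\lambda]$. Let $P_F=(I-A_F^{\mathsf T}A_F/\lambda)^m$, extended by zero outside $F$. Its absolute row sums are at most $2^m$. Since $z(1-z/\lambda)^{2m}\leq\lambda/(2m)$ on $[0,\lambda]$,
\begin{equation}\label{eq:traces}
\tr P_F^2\geq\dim\ker A_F\qquad\text{and}\qquad\tr(P_FA^{\mathsf T}AP_F)\leq\lambda n/(2m).
\end{equation}

Put $h=\alpha2^{-m}$ and $T=\lceil\sqrt m/h^2\rceil$. Starting from $y^0=x$, define
\[
F_s=\{\beta:y^s_\beta\geq\alpha\},\qquad y^{s+1}=y^s+hP_{F_s}\xi^s,
\]
where the $\xi^s$ are independent and uniform in $\{\pm1\}^{\cB}$. Then $(y^s)$ is a non-negative martingale. Its increments are orthogonal in $L^2$, so~\eqref{eq:traces} gives
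\begin{equation}\label{eq:loads}
\expn{\|A(y^s-x)\|^2}\leq\lambda n/\sqrt m\qquad\text{for }s\leq T.
\end{equation}
Also $\|y^T\|\leq\|Ay^T\|$ by non-negativity, and $\|Ax\|^2\leq tn$. Hence
\[
h^2\sum_{s<T}\expn{\dim\ker A_{F_s}}\leq\expn{\|y^T\|^2}\leq(t+1)n .
\]
We can therefore fix a deterministic $s<T$ for which $\nu\coloneqq\dim\ker A_{F_s}$ has mean at most $\alpha n$. Write $y=y^s$.

Call a vertex $v$ \emph{overloaded} if $(Ay)_v>1+\alpha$; for such $v$ we have $(Ay)_v\leq2\alpha^{-2}(Ay-Ax)_v^2$. \emph{Discard} the members outside $F_s$ and those containing an overloaded vertex, and let $K_0$ be the remaining family. By~\eqref{eq:loads}, the discarded members have expected total $y$-weight at most $2\alpha n$. By comparing ranks, every $K\subseteq K_0$ satisfies
\begin{equation}\label{eq:sparse}
|K|\leq|V(K)|+\nu .
\end{equation}

\smallskip\noindent\emph{Step 2: Peeling.}
Let $K_{j+1}=\{\beta\in K_j:y(N[\beta]\cap K_j)>\kappa-\theta\}$. Fix a deterministic $i\leq1/\alpha$ such that $p\coloneqq|K_i\setminus K_{i+1}|$ has mean at most $\alpha n$.

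For $\beta\in K_0$ we have $y(N[\beta])\leq|\beta|(1+\alpha)-(|\beta|-1)y_\beta$. So every $\beta\in K_{i+1}$ has $|\beta|=t$ and $y_\beta\leq1/t+2\theta$. If $v\in V(K_i)$ has degree less than $t$ in $K_i$, and $\beta$ is a member of $K_i$ at $v$ of largest $y$-weight, then
\[
y(N[\beta]\cap K_i)\leq(t-1)y_\beta+(t-1)(1+\alpha-y_\beta)\leq\kappa-\theta,
\]
so $\beta\notin K_{i+1}$. There are thus at most $tp$ such vertices, and~\eqref{eq:sparse} gives
\[
\sum_v(\deg_{K_i}(v)-t)_+\leq t\nu+t^2p .
\]
Let the \emph{core} $K$ consist of the members of $K_{i+1}$ all of whose vertices have degree at most $t$ in $K_i$. Discard $K_i\setminus K$, which has at most $p+(t+1)(t\nu+t^2p)$ members. Writing $z_\beta=\expn{y_\beta\mathbf 1_{\beta\text{ is discarded}}}$, we obtain
\begin{equation}\label{eq:lost}
\sum_\beta z_\beta=O_t(\alpha n)\leq\eps n .
\end{equation}

\smallskip\noindent\emph{Step 3: A first matching.}
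In this step, probabilities are conditional on $y$. The line graph of $K$ has maximum degree at most $d$, and its complete components of order $d+1$ are $t$-planes. Call such a plane $\Pi$ \emph{tight} if $y(\Pi)>\kappa-\theta$. A tight plane has $y(\Pi)\leq(1+\alpha)\kappa$, and each of its lines satisfies
\begin{equation}\label{eq:line}
y_\beta\geq\kappa-\theta-d(1/t+2\theta)\geq1/t-\zeta/2 .
\end{equation}
Independently for each tight plane, put one line in $\bM_0$, choosing $\beta$ with probability $y_\beta/y(\Pi)$. This probability is at least $1/(2t^2)$, and lies between $(1-\alpha)y_\beta/\kappa$ and $y_\beta/(\kappa-\theta)$. Call the chosen lines \emph{hard}. We extend $\bM_0$ so that every undiscarded $\beta$ outside the tight planes lies in $\bM_0$ with probability exactly $y_\beta/(\kappa-\theta)$.

First consider the other components of the line graph of $K$. In a plane that is not tight, choose at most one line, with the required probabilities. Any other component of order at most $d+1$ is $d$-colourable, and we take a random colour class. In the larger components, use independent uniform labels to order the members. Take all local minima, delete them and their neighbours, and take all local minima of what is left.

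A member $\beta$ of a larger component is taken in the first round with probability at least $1/(d+1)$. There is also an induced path $\beta\beta'\beta''$. If $\beta'',\beta',\beta$ are, in this order, the first three members of $(N[\beta]\cup N[\beta''])\cap K$, then $\beta$ is taken in the second round. So every member of $K$ outside the planes is taken with probability at least
\[
\frac1{d+1}+\frac1{(2d+2)^3}\geq\frac{1/t+2\theta}{\kappa-\theta}\geq\frac{y_\beta}{\kappa-\theta}.
\]
We obtain the exact probability by independent thinning.

Next process $K_j\setminus K_{j+1}$ for $j=i-1,\dots,0$. Within each of these sets, follow the classes of a fixed proper $t\Delta$-colouring of the line graph of $\cB$. When $\beta\in K_j\setminus K_{j+1}$ is reached, all its earlier neighbours lie in $K_j$. The probability that none of them is in $\bM_0$ is therefore at least
\[
1-\frac{y(N[\beta]\cap K_j)-y_\beta}{\kappa-\theta}\geq\frac{y_\beta}{\kappa-\theta}.
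\]
On this event, add $\beta$ according to an independent coin whose bias gives the required probability.

\smallskip\noindent\emph{Step 4: Sharing the surplus.}
Independently, \emph{propose} each light $\beta\in\cB$ with probability $\theta^2x_\beta$ and each heavy $\beta\in\cB$ with probability $\theta^3x_\beta$. A proposed member is \emph{accepted} if it meets no other proposed member and, in addition,
\begin{itemize}
\item it is light and meets no hard line, or
\item it is heavy and meets no heavy hard line.
\end{itemize}
Let $\bM$ consist of the accepted members and of the \emph{survivors}, that is, the members of $\bM_0$ that meet no accepted member. This is a matching, and no survivor is accepted.

Given $y$ and $\bM_0$, a heavy hard line always survives. A light hard line survives with probability at least $1-t\theta^3$. Any other member of $\bM_0$ survives with probability at least $1-t\theta^2\geq(\kappa-\theta)/\kappa$. Since $\expn{y_\beta}=x_\beta$, it follows that
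\[
\prob{\beta\text{ is a survivor}}\geq
\begin{cases}
(1/\kappa-\alpha)x_\beta-z_\beta&\text{if $\beta$ is heavy},\\
(1/\kappa-\alpha-t\theta^3)x_\beta-z_\beta&\text{if $\beta$ is light}.
\end{cases}
\]

Put $a=(2t^2)^{-t}$, and note that each $\beta$ meets at most $t$ tight planes. Each of these has a light line, so with probability at least $a$ they all choose light lines. Hence a heavy $\beta$ is accepted with probability at least $a\theta^3x_\beta/2$.

Now let $\beta$ be light. By~\eqref{eq:line} and Markov's inequality, $\beta$ is a line of a tight plane with probability at most $(1/t-\zeta)/(1/t-\zeta/2)\leq1-\zeta$. If it is not, then every tight plane has a line disjoint from $\beta$. Hence $\beta$ is accepted with probability at least $a\zeta\theta^2x_\beta/2$.

In both cases $\prob{\beta\in\bM}\geq(1/\kappa+\theta^4)x_\beta-z_\beta\geq x_\beta/(\kappa-\eta)-z_\beta$. The required inequality follows from~\eqref{eq:lost}.

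Finally, the construction has a bounded number of rounds, each of which inspects a bounded neighbourhood of each member. By induction on the rounds, the coin biases in Step~3 also depend only on the values of $y$ in a bounded neighbourhood. All these bounds depend only on $m,\alpha,\Delta,t$, so $\bM$ is $R$-local.
\end{proof}

We now pass to a distribution of rules that usually works for any given member. We call the indices of these rules \emph{seeds}.

\begin{lemma}[Local Matching Lemma]\label{lem:local}
Suppose $\eta\ll\zeta,1/t$. For all $k,\Delta$ and $\eps>0$ there are $\tau>0$ and $R$ with the following property. Let $\cB$ be a $k$-bounded family of maximum degree at most $\Delta$, and let $x$ be a $\zeta$-plane-free fractional matching supported on members of size at most $t$. Then there are $R$-local random matchings $\bM_\sigma\subseteq\cB$, indexed by a finite probability space $(\Sigma,\mu)$, such that for every $\beta\in\cB$:
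\begin{enumerate}
\item[(i)] $\prob{\beta\in\bM_\sigma}\geq\tau$ for all $\sigma\in\Sigma$;
\item[(ii)] $\mu\{\sigma:\prob{\beta\in\bM_\sigma}<x_\beta/(\kappa-\eta)\}\leq\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\tau\ll\eta,1/k,1/\Delta$ and an integer $Q\geq\max\{2,3k\Delta/\eps\}$. Say that a random matching $\bM$ \emph{serves} $\beta$ if $\prob{\beta\in\bM}\geq x_\beta/(\kappa-2\eta)-\tau$. We claim that, for some bounded $R'$ and all $w\in\mathbb R_{\geq0}^{\cB}$, some $R'$-local random matching serves all members except for a set of $w$-weight at most $\eps w(\cB)$.

We may ignore members with $w_\beta=0$ or $x_\beta=0$. Give each other member the height $\lfloor\log_Qw_\beta\rfloor$. Remove the members whose heights lie in the residue class modulo $Q$ of least weight. The rest fall into \emph{bands} of $Q-1$ consecutive heights. Weights in the same band differ by a factor of at most $Q^Q$, and weights in different bands by a factor of at least $Q$. Remove also every member that meets a member of a higher band. The total weight removed is at most $(1+k\Delta)w(\cB)/Q\leq2\eps w(\cB)/3$, and the bands are now vertex-disjoint.

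Apply Lemma~\ref{lem:average} to each band, with $2\eta$ and $\eps\tau/(3Q^Q)$ in place of $\eta$ and $\eps$. At most a proportion $\eps/(3Q^Q)$ of the members of the band are not served, and these carry at most a proportion $\eps/3$ of its weight. The union of these matchings proves the claim.

There are finitely many possible sets of served members. By the minimax theorem, there is a finitely supported distribution of $R'$-local random matchings under which each member is served with probability at least $1-\eps$. Modify each of them as follows. Mark members independently with probability $2\tau$, remove from the matching everything that meets a marked member, and add the marked members that meet no other marked member. The result is $(R'+1)$-local. Each $\beta$ is added with probability at least $\tau$, which gives~(i). A served $\beta$ now lies in the matching with probability at least
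\[
(1-2k\Delta\tau)\Bigl(\frac{x_\beta}{\kappa-2\eta}-\tau\Bigr)+\tau\geq\frac{x_\beta}{\kappa-\eta},
\]
which gives~(ii).
\end{proof}

\section{The Selection Lemma}\label{sec:select}
The purpose of this section is to assign seeds to colours in a way that changes slowly along a graph of bounded degree. It is essential that the error does not depend on the number of vertices, colours or seeds.

\begin{lemma}[Selection Lemma]\label{lem:select}
Suppose $1/\ell\ll1/\Delta$. Let $G$ be a finite graph of maximum degree at most $\Delta$, let $\cC$ be a finite set, and let $(\Sigma,\mu)$ be a finite probability space. Suppose each vertex has at most $\ell$ \emph{tests}, which are pairs $(L,S)$ with $L\subseteq\cC$, $|L|\leq\ell$ and $S\subseteq\Sigma$. Then there are maps $\sigma_v\colon\cC\to\Sigma$ such that, for every vertex $v$ and every test $(L,S)$ at $v$, at most $\mu(S)|L|+\ell^{9/10}$ elements $c\in L$ satisfy
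\begin{equation}\label{eq:fail}
\sigma_v(c)\in S\quad\text{or}\quad\sigma_u(c)\neq\sigma_v(c)\text{ for some neighbour $u$ of $v$}.
\end{equation}
\end{lemma}

We first prove a version with two seeds.

\begin{lemma}\label{lem:signs}
Let $\ell,\Delta,G,\cC$ be as above. Suppose each vertex $v$ has a collection $\cA_v$ of at most $3\ell$ subsets of $\cC$, each of size at most $\ell$. Then there are maps $s_v\colon\cC\to\{\pm1\}$ such that, for all $A\in\cA_v$ and all neighbours $u$ of $v$,
\[
\Bigl|\sum_{c\in A}s_v(c)\Bigr|\leq\ell^{7/8}\qquad\text{and}\qquad|\{c\in A:s_u(c)\neq s_v(c)\}|\leq\ell^{7/8}.
\]
\end{lemma}
\begin{proof}
Put $J=\lfloor\ell^{1/7}\rfloor$ and $r=\Delta+1$. For $y\in\mathbb R^{\cC}$ define
\[
g_{A,j}(y)=\Bigl|\sum_{c\in A}e^{\mathrm ijy(c)}\Bigr|^2,\qquad\Phi_v(y)=\sum_{A\in\cA_v}\sum_{j=1}^Jg_{A,j}(y)^2 .
\]
Let $g=g_{A,j}$, and write $\nabla^2$ for the Hessian. Differentiating gives
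\[
\|\nabla g\|^2\leq4j^2\ell g,\qquad\tr\nabla^2g=-2j^2(g-|A|),\qquad\|\nabla^2g\|_{\mathrm{op}}\leq4j^2\ell .
\]
So if $P$ is an orthogonal projection whose kernel has dimension at most $r$, then
\begin{align*}
\tfrac12\tr(P\nabla^2(g^2))=\|P\nabla g\|^2+g\tr(P\nabla^2g)&\leq j^2\bigl(-2g^2+(6+4r)\ell g\bigr)\\
&\leq-g^2+(3+2r)^2j^2\ell^2 .
\end{align*}
Summing, and writing $K=3(3+2r)^2J^3\ell^3$, we get
\begin{equation}\label{eq:drift}
\tfrac12\tr(P\nabla^2\Phi_v)\leq-\Phi_v+K .
\end{equation}

Give each vertex a vector $y_v\in\mathbb R^{\cC}$, initially zero. For a small $h>0$, perform $\lceil2h^{-2}\log\ell\rceil$ steps of the following kind. Let $P_v$ be the projection onto the orthogonal complement of the vectors $\nabla\Phi_v(y_v)$ and $y_v-y_u$, where $u$ ranges over the neighbours of $v$. Draw one uniform $\xi\in\{\pm1\}^{\cC}$, and simultaneously replace every $y_v$ by $y_v+hP_v\xi$. We let $h\to0$ with all other data fixed.

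For an edge $uv$ of $G$, both increments are orthogonal to $y_u-y_v$. So a step increases $\|y_u-y_v\|^2$ by exactly $h^2\|(P_u-P_v)\xi\|^2$, which has conditional mean $h^2\tr((P_u-P_v)^2)\leq2rh^2$. The first-order term in the Taylor expansion of $\Phi_v$ vanishes as well. So by~\eqref{eq:drift}, the new value of $\Phi_v(y_v)$ is at most
\[
(1-h^2)\Phi_v(y_v)+h^2K+h^2\bX+O(h^3),
\]
where $\bX$ is bounded independently of $h$ and has conditional mean zero.

When we iterate either recursion, the random error is a sum of $O(h^{-2})$ martingale differences of size $O(h^2)$. Its variance is $O(h^2)$, so it tends to zero in probability. The Taylor remainders contribute $O(h)$ in total. Since $G$ is finite and $\Phi_v(0)\leq3J\ell^5$, for small enough $h$ there is an outcome in which, at the end,
\[
\|y_u-y_v\|^2\leq5r\log\ell\qquad\text{and}\qquad\Phi_v(y_v)\leq\ell^{-2}\Phi_v(0)+K+1\leq3K
\]
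for all edges $uv$ and all vertices $v$.

For $A\in\cA_v$ and $j\leq J$, the corresponding exponential sum is now at most $(3K)^{1/4}=O_\Delta(\ell^{6/7})$ in absolute value. By~\eqref{eq:ET}, every arc contains its proportional share of the points $(y_v(c))_{c\in A}$, up to an error of $O_\Delta(\ell^{6/7}\log\ell)$.

Let $s_v(c)=1$ if $y_v(c)\in[0,\pi)$ modulo $2\pi$, and $s_v(c)=-1$ otherwise. The first conclusion follows. If $s_u(c)\neq s_v(c)$, then either $|y_u(c)-y_v(c)|>\ell^{-1/7}$, or $y_v(c)$ is within $\ell^{-1/7}$ of $\pi\mathbb Z$. The former holds for at most $5r\ell^{2/7}\log\ell$ elements $c$, and the latter for $O_\Delta(\ell^{6/7}\log\ell)$ elements of $A$. This gives the second conclusion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
For decreasing powers of two $N$, we construct maps $\sigma^N_v\colon\cC\times[N]\to\Sigma$. For a test $(L,S)$ at $v$, say that an element of $L\times[N]$ \emph{fails} if it satisfies~\eqref{eq:fail} for the maps $\sigma^N$, and let $b_N$ be the number of failing elements.

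For large enough $N$, there is a map $\phi\colon[N]\to\Sigma$ with $|\phi^{-1}(S)|/N\leq\mu(S)+1/\ell$ for all $S\subseteq\Sigma$. We start with $\sigma_v^N(c,a)=\phi(a)$, so that $b_N/N\leq\mu(S)|L|+1$.

Suppose that the maps $\sigma^{2N}$ are given. For each test $(L,S)$ at $v$, put three sets in $\cA_v$: the set $L\times[N]$, the set of its elements $(c,a)$ for which $(c,2a-1)$ fails, and the set of those for which $(c,2a)$ fails. Apply Lemma~\ref{lem:signs} with $\cC\times[N]$ and $N\ell$ in place of $\cC$ and $\ell$. Let $\sigma^N_v(c,a)$ be $\sigma_v^{2N}(c,2a-1)$ if $s_v(c,a)=1$, and $\sigma_v^{2N}(c,2a)$ otherwise.

If $(c,a)$ now fails, then either the element chosen by $v$ already failed, or some neighbour of $v$ has a different sign at $(c,a)$. Thus $b_N\leq b_{2N}/2+(\Delta+1)(N\ell)^{7/8}$. Dividing by $N$ and summing over the powers of two gives
\[
b_1\leq\mu(S)|L|+1+13(\Delta+1)\ell^{7/8}\leq\mu(S)|L|+\ell^{9/10}.
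\]
So the maps $\sigma_v(c)=\sigma^1_v(c,1)$ are as required.
\end{proof}

\section{Nibbling below the top cluster}\label{sec:nibble}
\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Choose $1/D,\delta\ll\gamma\ll\eps\ll\eta,1/k$, and put $J=\lceil1/\eps\rceil$ and $\ell=\lfloor(\kappa-\eta)D\rfloor\geq D$. Fix lists $L(e)$ of size $\ell$, and let $\cC$ be their union.

\smallskip\noindent\emph{Step 1: Separating the scales.}
We define graphs $G_1\subseteq\dots\subseteq G_{J+1}$ on $V(H)$, with maximum degrees bounded by constants $\Delta_1\leq\dots\leq\Delta_{J+1}$. All constants in this step are independent of $H$, $D$ and $\delta$. Let $G_1$ have no edges, and put $\Delta_1=1$.

Given $G_j$, let $\cB_j$ be the family of non-empty sets of size at most $k$ that induce connected subgraphs of $G_j$. Its maximum degree is bounded in terms of $\Delta_j$ and $k$. Let $m_j(\beta)$ be the number of edges $e$ of $H$ such that $\beta$ is a component of $G_j[e]$. Put $x_\beta=m_j(\beta)/D$ if $|\beta|\leq t$, and $x_\beta=0$ otherwise. Then $x$ is a fractional matching, and it is $\zeta$-plane-free because $m_j(\beta)\leq\codeg(\beta)$.

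Apply Lemma~\ref{lem:local}, with $2\eta$ in place of $\eta$, to obtain $\tau_j$, $R_j$ and a space $(\Sigma_j,\mu_j)$ of seeds of \emph{level} $j$. We may assume that $\tau_j$ decreases and $R_j\geq1$ increases with $j$. Put
\[
N_j=(\Delta_j+1)^{2kR_j},\qquad\delta_j=\frac{\gamma\tau_j^k}{2JkN_j},\qquad\Delta_{j+1}=N_j+\lceil k/\delta_j\rceil .
\]
Join distinct vertices in $G_{j+1}$ if their distance in $G_j$ is at most $2kR_j$ or their codegree is at least $\delta_jD$.

Say that $\beta\in\cB_j$ is \emph{good} for $\sigma\in\Sigma_j$ if
\begin{equation}\label{eq:good}
m_j(\beta)\leq(\kappa-2\eta)D\,\prob{\beta\in\bM_\sigma}.
\end{equation}
If $|\beta|>t$, then $m_j(\beta)\leq\delta D\leq\tau_jD$, so $\beta$ is good for every seed. Hence every $\beta\in\cB_j$ is good with $\mu_j$-probability at least $1-\eps$.

\smallskip\noindent\emph{Step 2: Choosing the seeds.}
Let $\Sigma$ be the disjoint union of $\Sigma_1,\dots,\Sigma_J$, and let $\mu$ be the average of the $\mu_j$. Consider an edge $e$ and a component $U$ of $G_{J+1}[e]$. A seed $\sigma$ of level $j$ \emph{suits} $U$ if $G_j[U]$ and $G_{j+1}[U]$ have the same components, and all of these are good for $\sigma$. The components can merge at most $k-1$ times as $j$ grows. So the set $S_U$ of seeds that do not suit $U$ satisfies $\mu(S_U)\leq k/J+k\eps\leq2k\eps$.

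Place the test $(L(e),S_U)$ at one vertex of $U$. Each vertex receives at most $D\leq\ell$ tests. Apply Lemma~\ref{lem:select} to the $k$th power of $G_{J+1}$, and fix the resulting maps $\sigma_v$.

Call $e$ \emph{admissible} for $c\in L(e)$ if, on each component $U$ of $G_{J+1}[e]$, the seed $\sigma_v(c)$ is constant and suits $U$. Each such $U$ is a clique in the $k$th power of $G_{J+1}$, so every edge is admissible for at least $(1-3k^2\eps)\ell$ colours. For such a colour, the \emph{blocks} of $e$ are the components of the graphs $G_j[U]$, where $j$ is the level of the seed on $U$. They partition $e$.

\smallskip\noindent\emph{Step 3: One colour.}
Fix a colour $c$, and let $j(v)$ be the level of $\sigma_v(c)$. If $u,w$ lie in different blocks of an admissible edge $e$ and $i=\max\{j(u),j(w)\}$, then
\begin{equation}\label{eq:gap}
uw\notin E(G_{i+1}),\qquad\text{and so}\qquad\codeg(\{u,w\})<\delta_iD .
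\end{equation}
Indeed, if $u,w$ lie in the same component $U$ of $G_{J+1}[e]$, this holds because their common seed suits $U$. Otherwise they are not even adjacent in $G_{J+1}$.

Sample all the matchings $\bM_\sigma$ independently. A block $\beta$ with seed $\sigma$ is \emph{selected} if $\beta\in\bM_\sigma$; let $p_\beta$ be the probability of this event. Intersecting blocks have the same seed, so distinct selected blocks are disjoint.

Call two vertices, possibly equal, \emph{close} if they have the same seed, of level $j$ say, and their distance in $G_j$ is at most $2kR_j$. A vertex of level $j$ is close to at most $N_j$ vertices. If two blocks have no close pair between them, then their selections are determined by disjoint sets of variables. By~\eqref{eq:gap}, this applies to any two blocks of an admissible edge.

Put $\rho=\tau_J^k$. Give each admissible edge $e$ an independent coin with success probability $\rho/\prod_\beta p_\beta\leq1$, where the product is over its blocks. Say that $e$ is \emph{kept} if its coin succeeds and all its blocks are selected. This has probability exactly $\rho$.

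Fix a block $\beta$, and let $\cE$ be the set of admissible edges that have $\beta$ as a block. For $f\in\cE$, let $\bX_f$ indicate that the coin of $f$ succeeds and that all its blocks other than $\beta$ are selected. These indicators are jointly independent of the selection of $\beta$. By~\eqref{eq:good},
\begin{equation}\label{eq:mean}
\sum_{f\in\cE}\expn{\bX_f}=|\cE|\rho/p_\beta\leq(\kappa-2\eta)\rho D .
\end{equation}
For $f,g\in\cE$, write $f\sim g$ if $f=g$ or some vertex of $f\setminus\beta$ is close to some vertex of $g\setminus\beta$. If $f\not\sim g$, then $\bX_f$ and $\bX_g$ are determined by disjoint sets of variables.

\begin{claim}\label{cl:near}
For every $f\in\cE$, we have $\sum_{g\sim f}\prob{\bX_g=1\mid\bX_f=1}\leq\gamma\rho D$.
\end{claim}
\begin{proof}[Proof of claim]
Fix $u\in\beta$. Given $g\sim f$ with $g\neq f$, let $w$ have the largest level among the vertices of $g\setminus\beta$ that are close to a vertex of $f\setminus\beta$. Put $i=\max\{j(u),j(w)\}$. The block $\beta$, and the blocks of $g$ containing a vertex close to $f\setminus\beta$, have level at most $i$. Each of them therefore has selection probability at least $\tau_i$. The remaining blocks of $g$ and the coin of $g$ are jointly independent of $\bX_f$. Thus $\prob{\bX_g=1\mid\bX_f=1}\leq\rho\tau_i^{-k}$.

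For a given $i$ there are at most $kN_i$ choices of $w$, and then at most $\delta_iD$ choices of $g$ by~\eqref{eq:gap}. So the sum is at most
\[
1+\sum_{i=1}^JkN_i\delta_i\tau_i^{-k}\rho D=1+\gamma\rho D/2\leq\gamma\rho D .\qedhere
\]
\end{proof}

For $e\in\cE$, put $\bZ_{\mathrm{near}}=\sum_{g\sim e}\bX_g$ and $\bZ_{\mathrm{far}}=\sum_{g\not\sim e}\bX_g$. Call $(e,c)$ \emph{usable} if $e$ is kept and, for each block $\beta$ of $e$,
\begin{equation}\label{eq:usable}
\bZ_{\mathrm{near}}\leq\sqrt\gamma\rho D\qquad\text{and}\qquad\bZ_{\mathrm{far}}\leq(\kappa-2\eta+\eps)\rho D .
\end{equation}

\begin{claim}\label{cl:usable}
If $e$ is admissible for $c$, then $(e,c)$ is usable with probability at least $(1-\eps)\rho$.
\end{claim}
\begin{proof}[Proof of claim]
Condition on $e$ being kept, and fix a block of $e$. By Claim~\ref{cl:near} and Markov's inequality, the first condition in~\eqref{eq:usable} fails with probability at most $\sqrt\gamma$. The variable $\bZ_{\mathrm{far}}$ is independent of the conditioning. By~\eqref{eq:mean} and Claim~\ref{cl:near}, its mean is at most $(\kappa-2\eta)\rho D$ and its variance is at most
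\[
\sum_{f\in\cE}\sum_{g\sim f}\expn{\bX_f\bX_g}\leq\kappa\gamma(\rho D)^2 .
\]
By Chebyshev's inequality, the second condition fails with probability at most $\kappa\gamma/\eps^2$. A union bound over the at most $k$ blocks proves the claim.
\end{proof}

\smallskip\noindent\emph{Step 4: All colours.}
Carry out Step~3 independently for every colour. By Claim~\ref{cl:usable} and Chernoff's bound, the probability that a given edge $e$ lies in fewer than $(1-5k^2\eps)\rho\ell$ usable pairs is $e^{-\Omega(D)}$. Vertices adjacent in $G_{J+1}$ are at bounded distance in $H$. So this event is determined by variables attached to sets and edges at bounded distance from $e$ in $H$, and it shares variables with only $D^{O(1)}$ of the other such events. By the Local Lemma, we can fix an outcome in which none of them occurs.

Form a $(k+1)$-bounded bipartite hypergraph with $X=E(H)$, which has the edge
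\[
\{e\}\cup\{(\beta,c):\beta\text{ is a block of $e$ for the colour $c$}\}
\]
for each usable pair $(e,c)$. By~\eqref{eq:usable}, each vertex $(\beta,c)$ has degree at most $D'\coloneqq(\kappa-2\eta+2\eps)\rho D$. Each vertex of $X$ has degree at least $(1-5k^2\eps)\rho\ell\geq(1+\eps)D'$.

A pair containing a vertex of $X$ has codegree at most $1$. If $e$ and $g$ share two blocks $\beta,\beta'$ for the colour $c$, then $g\sim e$ with respect to $\beta$. So~\eqref{eq:usable} bounds all other pair codegrees by $\sqrt\gamma\rho D\leq\sqrt\gamma D'$.

By Lemma~\ref{lem:bip}, some matching covers $X$. It assigns to each edge $e$ a colour $c\in L(e)$ for which $(e,c)$ is usable. Suppose two edges sharing a vertex $v$ receive the same colour $c$. Their blocks containing $v$ are both selected, so they are the same set $\beta$. The matching then covers $(\beta,c)$ twice, which is impossible. Hence the colouring is proper, and $\chi'_\ell(H)\leq\ell$.
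\end{proof}

\end{document}
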